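\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\epsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\var}{\operatorname{var}}

\title[Diffusion limit in the scattering regime]{Diffusion limit for the slow-fast standard map\\ in the scattering regime and beyond}
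\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the map $(x,z)\mapsto(x+\e^{-\alpha}\sin(2\pi x)+\e^{-(1+\alpha)}z,\ z+\e\sin(2\pi x))$. Blumenthal, De Simoi and Zhang proved a central limit theorem for its slow variable when $\alpha>8$. We prove convergence to Brownian motion for every $\alpha>1/2$. This includes the value $\alpha=1$ that arises in scattering by resonance. The underlying result is an invariance principle for the Chirikov standard map with large parameter $L$ over $L^\gamma$ iterates, for any $\gamma<4$ and with no exclusion of parameters. We show that the exponent $4$ is optimal for generic observables. We also prove that, on polynomial time scales, correlations decay down to the optimal level $L^{-2+o(1)}$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{The slow-fast standard map}

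Fix $\alpha>0$. For small $\e>0$, the slow-fast standard map of \cite{BDZ} is the area-preserving map of $\T^1\times\R$ given by
\[
G_\e(x,z)=\big(x+\e^{-\alpha}\sin(2\pi x)+\e^{-(1+\alpha)}z \bmod 1,\ z+\e\sin(2\pi x)\big).
\]
In one step $z$ changes by at most $\e$, while $x$ typically winds many times around the circle.

\subsection{Statement of results}

Along an orbit, $z_n-z_0=\e\sum_{i=0}^{n-1}\sin(2\pi x_i)$. If the phases $x_i$ were independent, $z$ would diffuse on the time scale $\e^{-2}$. The substitution $z=\e^{1+\alpha}y$, $L=\e^{-\alpha}$ turns $G_\e$ into the Standard Map
\[
F_L(x,y)=(x+y+L\sin(2\pi x),\ y+L\sin(2\pi x)),
\]
and the diffusive time becomes $L^{2/\alpha}$. So the smaller $\alpha$ is, the longer one must control $F_L$. The diffusion limit was proved in \cite{BDZ} for $\alpha>8$.

Below, sequences indexed by integers are extended to real times by linear interpolation.

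\begin{thmA}\label{thm:diffusion}
Let $\alpha>1/2$, and let $(X,Z)$ have an absolutely continuous law on $\T^1\times\R$, independent of $\e$. Put $Z^\e_n=\pi_zG_\e^n(X,Z)$. For every $T>0$, as $\e\to0$ the process
\[
t\mapsto Z^\e_{t\e^{-2}}-Z
\]
converges in distribution in $C[0,T]$ to Brownian motion with variance $t/2$. In particular, $Z^\e_{\lfloor\e^{-2}\rfloor}-Z$ converges in distribution to $\mathcal N(0,\frac12)$.
\end{thmA}

Theorem \ref{thm:diffusion} is a consequence of a limit theorem for $F_L$ acting on $\T^2$. Let $x_n$, $n\in\Z$, be the first coordinate of $F_L^n(x,y)$, and put $S_n\phi=\sum_{i=1}^n\phi(x_i)$.

\begin{thmA}\label{thm:CLT}
Let $\phi:\T^1\to\R$ be $C^1$ with $\int\phi=0$, and let $(x,y)$ have a fixed absolutely continuous law on $\T^2$. Suppose that $N=N(L)\to\infty$ and that $N\le L^\gamma$ for some $\gamma<4$. Then, as $L\to\infty$, the process $t\mapsto N^{-1/2}S_{Nt}\phi$ converges in distribution in $C[0,1]$ to Brownian motion with variance $t\int\phi^2$.
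\end{thmA}

The range in \cite{BDZ} is $N=o(L^{1/4})$. The exponent $4$ cannot be increased.

\begin{thmA}\label{thm:sharp}
Let $\gamma>4$ and let $r\ge1$ be an integer. Put $L_j=(j^2+9/(16\pi^2))^{1/2}$ and $N_j=\lfloor L_j^\gamma\rfloor$, and let $(x,y)$ be uniform on $\T^2$. For a residual set of $\phi$ in the space of $C^r$ functions on $\T^1$ with mean zero, the sequence $N_j^{-1/2}S_{N_j}\phi$, formed with $L=L_j$, is not tight.
\end{thmA}

Both theorems rest on a correlation estimate. An \emph{observable on} a bounded interval $I$ is a real or complex $C^1$ function $\Phi$ of the variables $(x_i)_{i\in I\cap\Z}$. We write $\|\Phi\|$ for the largest of the uniform norms of $\Phi$ and of its first partial derivatives, and $\E$ for the integral over $(x,y)\in\T^2$.

\begin{thmA}\label{thm:decay}
There is $c_0>0$ such that the following holds for all $M\ge3$, $\delta>0$ and $L\ge L_0(M,\delta)$. Let $1\le n\le L^M$, let $\Phi$ be an observable on $[-L^M,0]$ and let $\Psi$ be an observable on $[n,L^M]$. Then
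\[
|\E(\Phi\Psi)-\E\Phi\,\E\Psi|\le\|\Phi\|\,\|\Psi\|\cdot
\begin{cases}L^{-c_0}&\text{always},\\ L^{-2+\delta}&\text{if }n\ge L^\delta.\end{cases}
\]
\end{thmA}

The exponent $2$ is optimal as well. With a larger one, the proof of Theorem \ref{thm:CLT} would work for some $\gamma>4$, contrary to Theorem \ref{thm:sharp}.

Two questions are left open. We do not treat the borderline $N=L^{4+o(1)}$. Nor do we decide whether Theorem \ref{thm:diffusion} holds for $\alpha\le1/2$. The obstruction in Theorem \ref{thm:sharp} is a drift, and for the particular observable $\sin(2\pi x)$ the symmetry $(x,y)\mapsto(-x,-y)$ cancels it.

\subsection{Discussion of the model and previous work}

\subsubsection*{Scattering by resonance}
When an orbit of a slow-fast system crosses a resonance without being captured, its adiabatic invariant makes a small jump that depends on the fast phase \cite{Nei,Dol}. As explained in \cite{BDZ}, repeated crossings are modeled by $G_\e$ with $\alpha=1$. This case motivated that paper but lay outside its range. It requires $L^2$ iterates of $F_L$, and it is covered by Theorem \ref{thm:diffusion}.

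\subsubsection*{The Standard Map}
For large $L$, the map $F_L$ is strongly hyperbolic away from two thin strips around $x=\frac14,\frac34$. A visit to these strips can undo the expansion accumulated before it. Elliptic islands coexist with large hyperbolic sets \cite{Dua,Gor}. For suitable $L$ close to an integer there are islands on the scale $L^{-1}\times L^{-1}$, modeled on the conservative H\'enon map \cite{Chi,MSV}. An orbit that avoids them acquires a bias of order $L^{-2}$ per step, which competes with the fluctuations when $N\approx L^4$. This is the mechanism behind Theorem \ref{thm:sharp}.

Finite-time correlation bounds were obtained by Blumenthal \cite{Blu} and in \cite{BDZ}. The bound of \cite{BDZ} at time $n$ is $O(nL^{-3/4}+L^{-1/2})$. Dolgopyat, Fayad and Okunev \cite{DFO} proved analogous results for periodic repetitions of random surface maps. We know of no earlier improvement of the ranges in \cite{BDZ}.

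Recently OpenAI \cite{OAI} proved that $F_L$ has positive metric entropy for all large $L$. Slijep\v cevi\'c \cite{Sli} then showed that the entropy is $\log L+O(1)$, and that for fixed $c<1$ the Lyapunov exponent is at least $c\log L$ outside a set of area $O(1/\log L)$. These results concern infinite time. We need only polynomial times, but our exceptional sets must have area $o(N^{-1/2})$. Proposition \ref{prop:growth} gives area $L^{-2+\delta}$.

\subsubsection*{Background on the proof: cancellations}
The standard pair argument of \cite{BDZ} discards an orbit once it comes too close to the critical circles. On our time scales almost nothing would survive this. We show instead that $m$ visits to the strips destroy the expansion of at most $mL^{o(1)}$ steps.

A long cancellation is tested at pairs of times, one on each side of it, at which the expansion is comparable. At each pair, two reciprocal cosines must nearly add up to a slowly varying function, and this is rare. This test is due to \cite[Sections 3 and 4]{OAI} and was made explicit in \cite{Sli}. Lemma \ref{lem:local} is a form of it with a power saving. In those papers both sides of the cancellation must grow at nearly the maximal rate. We remove this hypothesis by means of Yomdin's reparametrizations \cite{Yom}, applied to the tangent dynamics in the spirit of \cite{BCS,Bur}. Any positive density of matched pairs then suffices, and a minimal counterexample always supplies such a density.

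To pass from expansion to mixing we insert a very small noise, as in the models of \cite{BXY}, and then remove it by shadowing. The gluing step in Lemma \ref{lem:doeblin} is related to the bridge estimate of \cite{OAI}. No result of \cite{BDZ,OAI,Sli} is used as an input.

\subsubsection*{Plan for the paper}
Section 2 contains preliminaries. Section 3 proves the expansion estimate, and Section 4 derives Theorem \ref{thm:decay} from it. Theorems \ref{thm:CLT} and \ref{thm:sharp} are proved in Section 5, and Theorem \ref{thm:diffusion} in Section 6.

\subsubsection*{Notation and conventions}
\begin{itemize}
\item We write $a\lesssim b$ or $a=O(b)$ for $|a|\le Cb$, and $a\approx b$ if $a\lesssim b\lesssim a$. Constants may depend on fixed exponents and fixed functions. They never depend on $L$, on times, or on the shifts $\omega$ introduced below.
\item In every statement, $L$ is large in terms of the fixed quantities.
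\item Vectors carry the maximum norm, and matrices the associated operator norm.
\item Throughout, $\eta=10^{-3}$ and $\Lambda=2\pi L+3$.
\end{itemize}

\section{Preliminaries}

\subsection{Coordinate change and shifted orbits}

Put $f(x)=2x+L\sin(2\pi x)$. Given a real sequence $\omega=(\omega_i)_{i\in\Z}$, an \emph{$\omega$-orbit} is a solution of
\[
x_{i+1}+x_{i-1}=f(x_i)+\omega_i\pmod1.
\]
Orbits of $F_L$ correspond to $\omega=0$. In that case the state $\bx_i=(x_i,x_{i+1})$ evolves by the map $F(x,x')=(x',f(x')-x)$.

For every $\omega$, the map $\bx_i\mapsto\bx_{i+1}$ is an area-preserving diffeomorphism of $\T^2$. We write $\P_\omega$ and $\E_\omega$ for the probability and expectation on $\omega$-orbits under which every $\bx_i$ is uniform. The family of all shifted recurrences is invariant under translation and reversal of time.

\subsection{Jacobi fields}

Put $V_i=f'(x_i)$. A \emph{Jacobi field}, or simply a field, along an orbit is a nonzero solution of
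\[
u_{i+1}+u_{i-1}=V_iu_i.
\]
We write $\bu_i=(u_i,u_{i+1})$, and $A_{i,j}$ for the matrix taking $\bu_i$ to $\bu_j$. It has determinant one, and $1\le\|A_{i,j}\|\le\Lambda^{|i-j|}$. For $i<j$, let $D_{i,j}$ be the value at $j$ of the field with $\bu_i=(0,1)$. This is an entry of $A_{i,j-1}$.

The Wronskian $W(u,v)=u_{i+1}v_i-u_iv_{i+1}$ does not depend on $i$, and $|W(u,v)|\le2|\bu_i||\bv_i|$. Expanding a vector in the basis $\bu_i,\bv_i$ gives
\begin{equation}\label{eq:basis}
|W(u,v)|\,\|A_{i,j}\|\le2\big(|\bu_i||\bv_j|+|\bv_i||\bu_j|\big).
\end{equation}
Two unit vectors agree up to sign with an error bounded by a constant times the modulus of their determinant. Also, for any matrix $A\neq0$ and any $s>0$,
\begin{equation}\label{eq:directions}
\text{the unit vectors $e$ with $|Ae|\le s\|A\|$ have angular measure $O(s)$.}
\end{equation}

\subsection{Predominant hyperbolicity}

A point $x$ is \emph{weak} if $|f'(x)|<\Lambda^{1-\eta}+1$, and a time $i$ is weak if $x_i$ is. A given time is weak with probability $O(L^{-\eta})$. The next lemma is the source of the exponent $2$ in Theorem \ref{thm:decay}.

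\begin{lem}\label{lem:crowded}
For $0<\sigma<\eta$ there is $r_0$ with the following property. For every $\omega$, the probability that a given block of at most $L^{\sigma/2}$ consecutive times contains more than $r_0$ weak times is $O(L^{-2+3\sigma})$.
\end{lem}

\begin{proof}
Call $x$ \emph{critical} if $|f'(x)|<L^\sigma$. The critical points have measure $O(L^{\sigma-1})$. Cut the rest of $[0,1)$ into $O(1)$ intervals $P$, such that on each of them $f'$ is monotone, has constant sign, and either all points or no points are weak.

Fix $a<b$ with $b-a\le L^\sigma$, and a set $J$ of times in $(a,b)$. Consider the event that no time in $(a,b)$ is critical and all times in $J$ are weak. We claim that the restriction of $\P_\omega$ to this event projects under $(x_a,x_b)$ to a measure with density at most $C(CL^{-\sigma})^{\#J}$.

Represent each $x_i$ in $[0,1)$. The \emph{symbol} of a time $i\in(a,b)$ consists of the interval $P\ni x_i$ and the integer $q=f(x_i)+\omega_i-x_{i-1}-x_{i+1}$. If two orbits have the same $x_a$, $x_b$ and symbols, their difference $d_i$ satisfies $L^\sigma|d_i|\le|d_{i-1}|+|d_{i+1}|$ on $(a,b)$, and so vanishes. The Jacobian of $\bx_a\mapsto(x_a,x_b)$ is $|D_{a,b}|\ge\prod_{a<i<b}(|V_i|-1)$. Hence the density is at most
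\[
\prod_{a<i<b}\ \sum_P\sum_{q\in\Z}\ \sup\Big\{\frac1{|f'(x)|-1}:\ x\in P,\ f(x)+\omega_i\in[q,q+2]\Big\},
\]
where $\sup\emptyset=0$ and only weak $P$ are allowed for $i\in J$. By monotonicity, the sum over $q$ is at most
\[
\int_P\frac{|f'|}{|f'|-1}\,dx+O(L^{-\sigma})=|P|+O(L^{-\sigma}).
\]
Each factor is therefore at most $1+O(L^{-\sigma})$, and is $O(L^{-\sigma})$ if $i\in J$. This proves the claim.

If the block contains two critical times, it contains two with no critical time between them. By the claim with $J=\emptyset$, this has probability $O(L^\sigma L^{2\sigma-2})$. If it contains at most one critical time and more than $2s+1$ weak times, then some interval without critical times contains $s$ weak ones. This has probability $O(L^\sigma L^{s\sigma/2}L^{-s\sigma})$. Take $s=\lceil6/\sigma\rceil$.
\end{proof}

\subsection{Reparametrization}

For a fixed integer $r$ and an interval $I$, put
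\[
\|g\|_I=\max_{0\le p\le r}|I|^p\sup_I|g^{(p)}|.
\]
This quantity does not increase when $I$ is replaced by a subinterval. We need the elementary one-dimensional case of Yomdin's lemma \cite{Yom}.

\begin{lem}\label{lem:yomdin}
There is $C_1=C_1(r,d)\geq 1$ with the following property. If $g:I\to\R^d$ satisfies $\|g\|_I\le B$ with $B\ge1$, then $\{|g|\le1\}$ is covered by at most $C_1B^{1/r}$ intervals $I'\subset I$ with $\|g\|_{I'}\le C_1$.
\end{lem}

\begin{proof}
Cut $I$ into $\lceil B^{1/r}\rceil$ equal pieces. On each piece, $g$ differs from a Taylor polynomial $P$ of degree $r-1$ by at most $1$ in the norm of that piece. Within the piece, $\{|P|\le2\}$ consists of $O(1)$ intervals $I'$. On each of them $\|P\|_{I'}=O(1)$, since all norms on polynomials of degree less than $r$ are equivalent.
\end{proof}

\section{Expansion on polynomial time scales}

The goal of this section is the following estimate.

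\begin{prop}\label{prop:growth}
Fix $M\ge3$ and $\delta>0$. For every $\omega$ and all $i,j$ with $1\le n=|i-j|\le L^M$,
\[
\P_\omega\big(\|A_{i,j}\|<\Lambda^{0.99n}\big)\le
\begin{cases}L^{-\eta/2}&\text{always},\\ L^{-2+\delta}&\text{if }n\ge L^\delta.\end{cases}
\]
\end{prop}

Sections 3.1 and 3.2 show that a field rarely has many matched pairs of times. Section 3.3 shows that a large loss of expansion produces many such pairs. Section 3.4 combines this with Lemma \ref{lem:crowded}.

\subsection{A sublevel estimate}

Put $\zeta=L^{-1+3\eta}$ and
\[
w(x)=\frac{f'(x)}{2\pi L}=\cos(2\pi x)+\frac1{\pi L}.
\]
The gaps between consecutive zeros of $w$ have length $\frac12+d$ where $w>0$, and $\frac12-d$ where $w<0$, with $d\approx1/L$. This small asymmetry is essential in the next proof.

\begin{lem}\label{lem:local}
Let $Y,Q$ be smooth real functions on $I=[\xi-2,\xi+2]$, and let $\kappa=Y'(\xi)$. Assume that
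\[
L^{-1/2}\lesssim|\kappa|\le1,\qquad|w(Y(\xi))|\gtrsim L^{-\eta},\qquad|Q(\xi)|\lesssim L^\eta,
\]
and that on $I$
\[
|Y''|\lesssim|\kappa|\zeta,\qquad|Y'''|\lesssim\zeta^2,\qquad|Q^{(p)}|\lesssim L\zeta^p\quad(1\le p\le4).
\]
Put $R=Q\cdot w\cdot(w\circ Y)+w+(Y')^2\,(w\circ Y)$. Then $\{|R|\le L^{-1.8}\}$ is covered by $O(1)$ intervals of length $L^{-\eta}$.
\end{lem}

\begin{proof}
Note that $Y'=\kappa(1+O(\zeta))$ and $Q,Q'=O(L^{3\eta})$ on $I$.

\emph{Step 1: $\|R\|_{C^1}\ge L^{-5/4}$.} Suppose not. Let $\xi_1<\dots<\xi_4$ be consecutive zeros of $w$ with $\xi\in[\xi_1,\xi_2]$. Evaluating $R$ at $\xi_\nu$ gives
\[
|w(Y(\xi_\nu))|\lesssim\kappa^{-2}L^{-5/4}\lesssim L^{-1/4}.
\]
Thus $Y(\xi_\nu)=y_\nu+O(\kappa^{-2}L^{-5/4})$ for some zero $y_\nu$ of $w$. The point $Y(\xi)$ lies between $Y(\xi_1)$ and $Y(\xi_2)$, at distance $\gtrsim L^{-\eta}$ from the zeros of $w$. So $y_1\ne y_2$, which forces $|\kappa|=1-o(1)$. Consequently the $y_\nu$ are consecutive zeros, and $Y(\xi_\nu)=y_\nu+O(L^{-5/4})$.

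Next, $R'(\xi_\nu)=w'(\xi_\nu)+\kappa^3w'(y_\nu)+o(1)$, and $|w'|=2\pi+o(1)$ at the zeros of $w$. Hence $w'(\xi_\nu)$ and $\kappa w'(y_\nu)$ have opposite signs. This means that the sign of $w$ between $\xi_\nu$ and $\xi_{\nu+1}$ is opposite to its sign between $y_\nu$ and $y_{\nu+1}$. So $Y$ takes long gaps to short ones and short gaps to long ones. The averages of $|Y'|$ over the three gaps are therefore
\[
1\mp4d,\qquad1\pm4d,\qquad1\mp4d,
\]
up to errors $o(1/L)$. But $Y'$ is within $O(\zeta^2)=o(1/L)$ of an affine function, whose averages over consecutive intervals are monotone. This is a contradiction.

\emph{Step 2: the covering.} Write $s=x-\xi$, $\ell(s)=Y(\xi)+\kappa s$ and $b=Y''(\xi)/2$. In the definition of $R$, replace $Q$ by its cubic Taylor polynomial, $Y'$ by $\kappa+2bs$, and $w\circ Y$ by $w(\ell(s))+bs^2w'(\ell(s))$. The resulting function $R_0$ satisfies
\[
\|R-R_0\|_{C^1}\lesssim L^{3\eta}\zeta^2+L\zeta^4\lesssim L^{-1.9}.
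\]
It is a combination of the exponentials $e^{2\pi\mathrm i(a+a'\kappa)s}$, $a,a'\in\{0,\pm1\}$, with polynomial coefficients of degree at most $5$. So it solves a monic linear differential equation of order $54$ with bounded constant coefficients. It follows that at every $x\in I$,
\[
\max_{p<54}|R_0^{(p)}(x)|\approx\|R_0\|_{C^{54}(I)}\gtrsim L^{-5/4}.
\]
Hence $I$ splits into $O(1)$ intervals, on each of which $|R_0^{(p)}|\gtrsim L^{-5/4}$ for one fixed $p<54$. On such an interval, the set $\{|R_0|\le L^{-7/4}\}$ is empty if $p=0$. If $p\ge1$, it has $O(1)$ components by Rolle's theorem. Taking a $p$-th finite difference shows that each component has length $O(L^{-1/(2p)})$, which is less than $L^{-\eta}$. Finally, $\{|R|\le L^{-1.8}\}\subset\{|R_0|\le L^{-7/4}\}$.
\end{proof}

\subsection{Matched pairs}

\begin{defn}
Let $u$ be a field and let $j-i\ge3$. Put $U=\max(|u_i|,|u_j|)$ and $\kappa=\min(|u_i|,|u_j|)/U$. The pair $(i,j)$ is \emph{matched} for $u$ if $U>0$ and
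\begin{itemize}
\item[(M1)] $\kappa\ge\Lambda^{-1/2}$, and $|u_l|\le\Lambda^{-1+\eta}U$ for $i<l<j$;
\item[(M2)] neither $i$ nor $j$ is weak, and $\|A_{i,j-1}\|\le10/\kappa$;
\item[(M3)] $\displaystyle\Big|D_{i,j}+\frac{u_j}{u_iV_i}+\frac{u_i}{u_jV_j}\Big|\le10\Lambda^{-3+3\eta}/\kappa$.
\end{itemize}
\end{defn}

By (M1), $|\bu_i|=|u_i|$ and $|\bu_{j-1}|=|u_j|$. No rate of growth is assumed between $i$ and $j$.

\begin{prop}\label{prop:matched}
Fix $\beta>0$. Let $c\in\Z$, $n\ge1$ and $e\in\{(1,0),(0,1)\}$, and let $u$ be the field with $\bu_c=e$. For every $\omega$, the probability that $u$ has $q\ge\beta n$ matched pairs $(i_\nu,j_\nu)$ with
\[
c-n\le i_q<\dots<i_1<c<c+1<j_1<\dots<j_q\le c+n
\]
is at most $L^{-\beta\eta n/2}$.
\end{prop}

\begin{proof}
By Fubini's theorem it suffices to work on a segment $\bx_c(t)=\bp+te$, $t\in[0,1]$. There $dx_l/dt=u_l$ for all $l$. We use the norms $\|\cdot\|_I$ with a fixed $r\ge\max(4,32/(\beta\eta))$.

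\emph{Fixing the data.} Fix the pairs, in at most $4^n$ ways. Choose a chain of at most $2n+1$ integer intervals
\[
[c,c+1]=\Delta_0\subset\Delta_1\subset\dots\subset[i_q,j_q],
\]
each extending the previous one by at most one time on each side. We require that each $[i_\nu,j_\nu]$ occurs, immediately after $[i_\nu+1,j_\nu-1]$, and we call these $q$ intervals matched.

The \emph{quantities} of $\Delta_k=[i,j]$ are the vectors $\bu_i,\dots,\bu_{j-1}$ and the matrix $A_{i,j-1}$. The \emph{size} of a quantity is its norm rounded up to a power of two. Each step of the chain brings at most three new quantities, and each new size is within a factor $2\Lambda^2$ of an old one. So there are at most $(C\log L)^{6n}$ possible lists of sizes. Fix one, and let $E$ be the set of $t$ with the given matched pairs and sizes. We may assume $E\ne\emptyset$.

Let $U_k$ be the largest size of a vector of $\Delta_k$. Put $\ell_0=1$ and
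\[
\ell_k=L^{-\eta}/U_k\ \text{ if $\Delta_k$ is matched},\qquad\ell_k=\min(\ell_{k-1},1/U_k)\ \text{ otherwise}.
\]
Then $\ell_k$ is nonincreasing and $L^{-\eta}\le\ell_kU_k\le1$. We shall cover $E$ by $n_k$ intervals $I$ of length at most $\ell_k$, on each of which every quantity of $\Delta_k$ has norm $\|\cdot\|_I$ at most $C_1$ times its size. Here $C_1=C_1(r,8)$. We will have $n_0=1$ and
\begin{equation}\label{eq:count}
n_k\ell_k\le CL^{4/r}\,n_{k-1}\ell_{k-1}\cdot
\begin{cases}L^{-\eta}&\text{if $\Delta_k$ is matched},\\1&\text{otherwise}.\end{cases}
\end{equation}
This gives $\Leb E\le(CL^{4/r})^{2n}L^{-\beta\eta n}$. Summing over the data then proves the proposition.

\emph{A general step.} For $k=0$ take $I=[0,1]$. Let $I$ belong to the cover for $\Delta_{k-1}$, and let $l$ be an endpoint of $\Delta_{k-1}$. Since $dx_l/dt=u_l$ and $|I|\,\|u_l\|_I\le C_1$, the chain rule gives $\|V_l\|_I\lesssim L$. The new quantities come from the old ones by multiplying by at most two one-step matrices, which involve only these $V_l$. Divided by their sizes, they form a map $g$ with $\|g\|_I\lesssim L^4$ and $|g|\le1$ on $E$. Lemma \ref{lem:yomdin} covers $E\cap I$ by $O(L^{4/r})$ intervals $I'\subset I$ on which all the required norm bounds hold. If $\Delta_k$ is not matched, cut each $I'$ into at most $2\ell_{k-1}/\ell_k$ pieces of length at most $\ell_k$.

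\emph{A matched step.} Let $\Delta_k=[i,j]$ be matched. By (M1), $U_k\gtrsim L^{1-\eta}U_{k-1}$, so $\ell_{k-1}U_k\gtrsim L^{1-2\eta}$. For \eqref{eq:count}, we must cover $E\cap I'$ by
\[
O(L^{-\eta}\ell_{k-1}/\ell_k)=O(\ell_{k-1}U_k)
\]
subintervals of $I'$ of length at most $\ell_k$. This is immediate if $|I'|\le L^{-\eta}\ell_{k-1}$. Otherwise
\begin{equation}\label{eq:long}
|I'|\,U_k\gtrsim L^{1-3\eta}=1/\zeta.
\end{equation}
The points within $10/U_k$ of the ends of $I'$ are covered by $O(L^\eta)$ intervals of length $\ell_k$. Cut the rest of $I'$ into $O(\ell_{k-1}U_k)$ pieces of length at most $1/U_k$. It suffices to cover the part of $E$ in each piece by $O(1)$ intervals of length $\ell_k$.

Let $t_0\in E$ lie in such a piece. Suppose that $|u_j|\ge|u_i|$ at $t_0$; the other case is symmetric. By \eqref{eq:long} and the norm bounds, $u_j(t)=u_j(t_0)(1+O(\zeta))$ for $|t-t_0|\le10/U_k$. Also $U_k/2<|u_j(t_0)|\le U_k$. So a lift $x$ of $x_j(t)$ can serve as a coordinate ranging over $[\xi-2,\xi+2]$, where $\xi=x(t_0)$, and this range contains the piece.

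Put $\kappa=u_i(t_0)/u_j(t_0)$. For $p\le4$, the $p$-th derivatives in $x$ of $u_i$, $u_j$ and $D_{i,j}$ are $O(\zeta^p)$ times $|u_i(t_0)|$, $|u_j(t_0)|$ and $1/|\kappa|$ respectively. This follows from \eqref{eq:long}, the norm bounds and (M2). Set
\[
Y=x_i,\qquad\text{so that }Y'=u_i/u_j,\qquad\text{and}\qquad Q=2\pi L\,Y'D_{i,j}.
\]
These functions satisfy the derivative bounds of Lemma \ref{lem:local}. Its three hypotheses at $\xi$ follow from (M1)--(M3). Multiplying (M3) by $Y'V_iV_j/(2\pi L)$ shows that $|R|\lesssim L^{-2+3\eta}$ on $E$. Lemma \ref{lem:local} now covers the part of $E$ in the piece by $O(1)$ intervals of length $L^{-\eta}$ in $x$, hence of length $O(\ell_k)$ in $t$.
\end{proof}

\subsection{Hills}

The \emph{height function} of a field $u$ is $h_u(i)=\log_\Lambda|\bu_i|$, extended linearly between integers. It is $1$-Lipschitz. Call an integer $i$ \emph{marked} if $i$ or $i+1$ is weak. Applying the Jacobi equation at the larger of the two entries of $\bu_i$ shows that
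\begin{equation}\label{eq:unmarked}
\max\{h_u(i-1),h_u(i+1)\}\ge h_u(i)+1-\eta\qquad\text{if $i$ is not marked.}
\end{equation}
For a real interval $J$, let $m(J)$ be the number of marked integers in its interior. By \eqref{eq:unmarked}, each unmarked integer is the lower end of a step of size at least $1-\eta$. So the total variation satisfies
\begin{equation}\label{eq:varlower}
\var_Jh_u\ge(1-\eta)(|J|-m(J)-3).
\end{equation}

A \emph{hill} of $u$ is a compact real interval $J$ such that $h_u$ attains its minimum over $J$ at both endpoints. Its \emph{height} is $\max_Jh_u-\min_Jh_u$. Thus a hill records expansion that is later lost. If the height is positive, the maximum is attained at an interior integer, and this integer is marked by \eqref{eq:unmarked}.

Fix $\theta\in(0,1)$ and $K\ge1$, and put $\mu(J)=m(J)|J|^\theta$. A hill $J$ is \emph{tall} if its height exceeds $K\mu(J)$.

\begin{lem}\label{lem:variation}
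If $u$ has no tall hill contained in $J=[a,b]$, then
\[
\var_Jh_u\le h_u(a)+h_u(b)-2\min_Jh_u+C_\theta K\mu(J),
\]
where $C_\theta$ depends only on $\theta$.
\end{lem}

\begin{proof}
Write $h=h_u$. First let $J$ be a hill, of height $H$. We show that $\var_Jh\le2H+C'K\mu(J)$, with $C'=2/(2^\theta-1)$, by induction on the number of integers in the interior of $J$.

Remove from $J$ the longest initial interval on which $h$ is nondecreasing and the longest final interval on which it is nonincreasing. If nothing remains, the variation is $2H$. Otherwise let $t$ be an integer minimizing $h$ on what remains. At the level $h(t)$ there are two hills $J_1,J_2\subset J$ with common endpoint $t$, such that $h$ is monotone on either side of $J_1\cup J_2$. Let their heights be $H_1,H_2$, and suppose $|J_1|\le|J_2|$. By induction,
\begin{align*}
\var_Jh&=2(H-\max(H_1,H_2))+\var_{J_1}h+\var_{J_2}h\\
&\le2H+2\min(H_1,H_2)+C'K(\mu(J_1)+\mu(J_2)).
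\end{align*}
Since $H_1\le K\mu(J_1)$ and $\mu(J)\ge2^\theta\mu(J_1)+\mu(J_2)$, the induction closes. As $J$ is not tall, we get $\var_Jh\le(2+C')K\mu(J)$.

For general $J$, let $c$ minimize $h$ on $J$. Put $h_*(t)=\min_{[a,t]}h$ for $t\le c$ and $h_*(t)=\min_{[t,b]}h$ for $t\ge c$. The variation of $h_*$ is $h(a)+h(b)-2h(c)$. The closures of the components of $\{h>h_*\}$ are hills on which $h_*$ is constant. Add their variations, using the superadditivity of $\mu$.
\end{proof}

\begin{prop}\label{prop:hills}
For $\theta\in(0,1)$ and $M\ge3$ there is $K$ with the following property. For every $\omega$ and $n\le L^M$, outside an event of probability at most $L^{-3}$, no field has a tall hill contained in $[0,n]$.
\end{prop}

\begin{proof}
Consider an orbit along which some field has a tall hill in $[0,n]$. Among all such fields and hills, choose $v$ and $J=[a,b]$ with $m=m(J)$ minimal. Let $H$ be the height of $J$, and let $c$ be an integer at which $h_v$ is maximal on $J$. Then $c$ is marked, so $m\ge1$. Both $c-a$ and $b-c$ are at least $H$. From $H>Km|J|^\theta$ and $|J|\geq 2H$ we get
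\[
H\ge K,\qquad m\le H/K.
\]
An interval contained in $[a,c]$ or $[c,b]$ has fewer than $m$ marked interior points. By minimality, \emph{no field has a tall hill in $[a,c]$ or in $[c,b]$}. Applying Lemma \ref{lem:variation} to $v$ on these two intervals, and then \eqref{eq:varlower}, gives
\[
|J|\le C_2H,\qquad C_2=C_2(\theta).
\]

Normalize $v$ so that $|\bv_c|=1$. Choose $u$ with $\bu_c\in\{(1,0),(0,1)\}$, and the sign of $v$, so that $W(u,v)=1$. Write $h=h_u$. Then $h(c)=0$. Since $h+h_v\ge-\log_\Lambda2$, we have $h(a),h(b)\ge H-1$. We shall find a number of matched pairs for $u$ proportional to $H$.

\emph{Step 1: many levels are crossed monotonically on both sides.} For $t\in J$, let $h_*(t)$ be the minimum of $\max(h,0)$ between $t$ and the endpoint of $J$ on the same side of $c$. The closures $J_\nu$ of the components of $\{h>h_*\}$ are hills of $u$ of positive height. So there are at most $m$ of them. Each lies on one side of $c$, hence is not tall and has length at most $|J|-H$. The sum of their heights is therefore at most
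\[
Km(|J|-H)^\theta\le(1-1/C_2)^\theta H=:(1-\beta_0)H,
\]
where $\beta_0>0$ depends only on $\theta$.

Put $M'=M+10$. Call a level $y\in[M'+1,H-M'-2]$ \emph{free} if the band $[y-M',y+M']$ meets no $h(J_\nu)$ and contains no value of $h$ at a marked integer in $(a,b)$. The free levels have measure at least $\beta_0H-7M'm$, which is at least $\beta_0H/2$ for large $K$. So we can choose at least $\beta_0H/40$ free levels at mutual distance at least $10$.

Let $y$ be free. On $[c,b]$ the function $h_*$ is nondecreasing, and $h=h_*$ on the interval where $h_*$ lies in the band. Before this interval $h$ is below the band, and after it $h$ is above the band. The integers $l$ of the interval are unmarked, so \eqref{eq:unmarked} gives $h(l+1)\ge h(l)+1-\eta$. In particular $|\bu_{l+1}|=|u_{l+2}|$. The same holds on $[a,c]$ with time reversed.

Choose $j>c$ with $h(j-1)\in[y,y+1]$, and then $i<c$ with $|h(i)-h(j-1)|\le\frac12$, both in $J$. Then $|\bu_{j-1}|=|u_j|$ and $|\bu_i|=|u_i|$. Moreover (M1) holds, and $i,j$ are not weak.

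\emph{Step 2: the pair $(i,j)$ is matched.} Let $\varrho_l\bu_l$ be the orthogonal projection of $\bv_l$ onto the line of $\bu_l$. Since $W(u,v)=1$, we have $|\bv_l-\varrho_l\bu_l|\lesssim1/|\bu_l|$. Applying $A_{l,l+1}$ to this difference gives
\[
|\varrho_{l+1}-\varrho_l|\lesssim\frac{\Lambda}{|\bu_l||\bu_{l+1}|}.
\]
At $l=\lfloor b\rfloor$ we have $|\varrho_l|\lesssim|\bv_l|/|\bu_l|\lesssim|\bv_l|^2\le\Lambda^{2-2H}$.

Now let $l$ be the last integer of $[c,b]$ with $h(l)\le y+M'$. Summing at most $L^M$ increments, we obtain
\[
|v_{l+1}/u_{l+1}|\lesssim|\varrho_l|+|\bu_l|^{-2}\lesssim L^M\Lambda^{2-2y-2M'}\le\Lambda^{-2y-10}.
\]
On the other hand, $W(u,v)=1$ gives
\[
\frac{v_j}{u_j}=\sum_{s=j}^{l}\frac1{u_su_{s+1}}+\frac{v_{l+1}}{u_{l+1}}.
\]
The first term of the sum has modulus at least $\Lambda^{-2y-3}$. Each further term is at most $\Lambda^{-2+2\eta}$ times the previous one in modulus. Also $u_{j+1}=V_ju_j-u_{j-1}$, with $|u_{j-1}|\le\Lambda^{-2+2\eta}|V_ju_j|$. Together with the symmetric argument on $[a,c]$, this yields
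\begin{equation}\label{eq:tails}
|V_ju_jv_j-1|\le3\Lambda^{-2+2\eta},\qquad|V_iu_iv_i+1|\le3\Lambda^{-2+2\eta}.
\end{equation}
The field $v_iu-u_iv$ vanishes at $i$ and equals $1$ at $i+1$. So $D_{i,j}=v_iu_j-u_iv_j$, and \eqref{eq:tails} gives (M3). From \eqref{eq:tails} and $W(u,v)=1$ we also get $|\bv_{j-1}|\le2/|u_j|$ and $|\bv_i|\le2/|u_i|$. Then \eqref{eq:basis} gives (M2).

\emph{Step 3: conclusion.} The pairs obtained from the chosen levels are strictly nested. They lie within distance $n'=\lceil|J|\rceil$ of $c$, and $K\le n'\le2C_2H$. There are at least $\beta n'$ of them, where $\beta=\beta_0/(80C_2)$ does not depend on $K$. By Proposition \ref{prop:matched}, summed over $c$, $e$ and $n'$, the orbit lies in an event of probability at most
\[
2L^M\sum_{n'\ge K}L^{-\beta\eta n'/2}.
\]
This is at most $L^{-3}$ if $K$ is large.
\end{proof}

\subsection{Proof of Proposition \ref{prop:growth}}

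By translating and reversing time, we may take $(i,j)=(0,n)$. If none of the times $1,\dots,n$ is weak, the field with $\bu_0=(0,1)$ shows that $\|A_{0,n}\|\ge\Lambda^{(1-\eta)n}$. This proves the first bound for $n\le L^{\eta/4}$. It remains to prove both bounds for $n\ge L^\sigma$, where $\sigma=\min(\eta,\delta)/4$.

Take $\theta=\sigma/(4M)$, so that $n^\theta\le L^{\sigma/4}$, and discard the event of Proposition \ref{prop:hills}. By \eqref{eq:directions}, along each orbit there is a field with $|\bu_0|=1$ and $|\bu_l|\gtrsim1/n$ for all $0\le l\le n$. For this field $\min_{[0,n]}h_u\ge-M-1$. Lemma \ref{lem:variation} and \eqref{eq:varlower} give
\[
\log_\Lambda\|A_{0,n}\|\ge h_u(n)\ge(1-\eta)n-CL^{\sigma/4}\big(m([0,n])+1\big).
\]
So if $\|A_{0,n}\|<\Lambda^{0.99n}$, the number of weak times in $[1,n]$ is $\gtrsim nL^{-\sigma/4}$. By Markov's inequality this has probability $O(L^{\sigma/4-\eta})$, which proves the first bound.

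For the second, cut $[1,n]$ into blocks of $\lfloor L^{\sigma/2}\rfloor$ times, the last possibly shorter. The blocks with at most $r_0$ weak times contribute only $O(nL^{-\sigma/2})$ weak times in total. Hence a proportion $\gtrsim L^{-\sigma/4}$ of the blocks must contain more than $r_0$. By Lemma \ref{lem:crowded} and Markov's inequality, this has probability $O(L^{-2+13\sigma/4})$. Since $13\sigma/4<\delta$, the proof is complete. \qed

\section{Correlation decay}

Suppose that $\omega_m,\omega_{m+1}$ are chosen independently and uniformly in $[0,1)$, and that all other shifts vanish. Given $\bx_{m-1}$, the state $\bx_{m+1}$ is then uniform. Therefore, after averaging over these two shifts,
\begin{equation}\label{eq:indep}
(x_i)_{i\le m}\text{ and }(x_i)_{i>m}\text{ are independent, and each has its law under }\P_0.
\end{equation}
We shall compare $\P_0$ with such randomized laws by shadowing.

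\subsection{Changing two shifts}

Put $\lambda=\Lambda^{3/4}$. Fix integers $a,m,b$ with $m-a\ge15$ and $b-m\ge15$, and unit vectors $e^\pm$. Along any orbit, let $u$ and $v$ be the fields with $\bu_a=e^-$ and $\bv_b=e^+$. Put
\[
[u]=\max_{a\le i\le m+1}\lambda^{m+1-i}|u_i|,\qquad[v]=\max_{m\le i\le b+1}\lambda^{i-m}|v_i|.
\]
For $B\ge1$, call the orbit \emph{$B$-regular} if $[u][v]\le B|W(u,v)|$. For example, suppose that
\begin{equation}\label{eq:strong}
|\bu_i|\le\Lambda^{-0.8(m-i)}|\bu_m|\quad(a\le i\le m),\qquad
|\bv_i|\le\Lambda^{-0.8(i-m)}|\bv_m|\quad(m\le i\le b).
\end{equation}
Then $[u]=|u_{m+1}|$ and $[v]=|v_m|$, and the orbit is $2$-regular.

\begin{lem}\label{lem:shadow}
Let $\omega'$ differ from $\omega$ only at $m$ and $m+1$, and by at most $\rho$, where $\rho B^2\le4$. There is an injection $(x_i)\mapsto(x_i')$ from the $B$-regular $\omega$-orbits to the $\omega'$-orbits, with Jacobian $1+O(\rho B^2L^{-1/2})$, such that
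\[
|x_i'-x_i|\lesssim\rho B\lambda^{-d(i)}\quad(a\le i\le b+1),\qquad d(i)=\max(m+1-i,\ i-m).
\]
Consequently, for every observable $\Phi$ on $[a,b]$,
\begin{equation}\label{eq:stability}
|\E_{\omega'}\Phi-\E_\omega\Phi|\lesssim\|\Phi\|\big(\P_\omega(\text{not $B$-regular})+\rho B^2L^{-1/2}\big).
\end{equation}
\end{lem}

\begin{proof}
Let $\omega(s)=\omega+s(\omega'-\omega)$ for $s\in[0,1]$. We move through $\omega(s)$-orbits according to
\begin{equation}\label{eq:flow}
\frac{dx_i}{ds}=-\frac1{W(u,v)}\sum_{l\in\{m,m+1\}}(\omega_l'-\omega_l)\,u_{\min(i,l)}v_{\max(i,l)},
\end{equation}
where $u,v$ are computed along the current orbit. The right side solves the differentiated recurrence $\dot x_{i+1}+\dot x_{i-1}-V_i\dot x_i=\omega_i'-\omega_i$. So \eqref{eq:flow} amounts to a differential equation for $\bx_a\in\T^2$, which is smooth wherever $W=W(u,v)$ is nonzero. Its time-one map is injective and smooth where it is defined.

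Start from a $B$-regular orbit. Write $u,v,W,V_i$ for the values at $s=0$, and use tildes for the values at $s$. As long as
\begin{equation}\label{eq:bootstrap}
[\tilde u]\le2[u],\qquad[\tilde v]\le2[v],\qquad|\tilde W|\ge|W|/2,
\end{equation}
equation \eqref{eq:flow} gives $|\tilde x_i-x_i|\lesssim\rho B\lambda^{-d(i)}$, and hence $|\tilde V_i-V_i|\lesssim\Lambda\rho B\lambda^{-d(i)}$. By variation of constants, for $a\le j\le m+1$,
\begin{align*}
|\tilde u_j-u_j|=\Big|\sum_{a<l<j}D_{l,j}(\tilde V_l-V_l)\tilde u_l\Big|
&\lesssim\rho B[u]\sum_{l<j}\Lambda^{j-l}\lambda^{-2(m+1-l)}\\
&\lesssim\rho BL^{-1/2}[u]\,\lambda^{-2(m+1-j)}.
\end{align*}
Thus $[\tilde u-u]\lesssim\rho BL^{-1/2}[u]$, and likewise for $v$. Evaluating the Wronskian at $m$ gives
\[
|\tilde W-W|\lesssim\rho BL^{-1/2}[u][v]\le\rho B^2L^{-1/2}|W|.
\]
These estimates improve on \eqref{eq:bootstrap}. So the solution exists up to $s=1$ and satisfies them throughout.

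Along the flow, $\bx_a$ moves parallel to $e^-$ and $\bx_b$ moves parallel to $e^+$. On local lifts, $\det(e^-,\bx_a)$ and $\det(e^+,\bx_b)$ are therefore conserved. As functions of $\bx_a$, they have Jacobian $\pm\tilde W$. Hence the Jacobian of the flow is $W/\tilde W$, as required.

Finally, \eqref{eq:stability} follows by changing variables, since $\sum_i\lambda^{-d(i)}\lesssim L^{-1/2}$.
\end{proof}

\subsection{Most orbits are regular}

For the rest of this section, fix $M\ge3$ and $0<\delta<1/2$. Let $k$ be the least power of two with $k\ge L^\delta$, and let $n_*$ be the least power of two with $n_*\ge2L^M$.

\begin{lem}\label{lem:regular}
Let $a=m-n_*$ and $b=m+n_*$. For every $\omega$ there are unit vectors $e^\pm$ such that
\[
\P_\omega(\text{not $2$-regular})\lesssim L^{-\eta/2}\log L,\qquad
\P_\omega(\text{not $\Lambda^{4k}$-regular})\lesssim L^{-2+\delta}\log L.
\]
\end{lem}

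\begin{proof}
By \eqref{eq:directions} and Fubini's theorem, we can choose $e^\pm$ so that $|\bu_m|\ge L^{-3}\|A_{a,m}\|$ and $|\bv_m|\ge L^{-3}\|A_{b,m}\|$ outside an event of probability $O(L^{-3})$. Let $k'$ be $1$ or $k$. By Proposition \ref{prop:growth}, outside an event whose probability obeys the corresponding bound of the lemma, we also have
\[
\|A_{m\pm n,m}\|\ge\Lambda^{0.99n}\qquad\text{for all powers of two }n\in[k',n_*].
\]

We claim that $|\bu_m|\ge\Lambda^{0.9n}|\bu_{m-n}|$ for these $n$. This holds for $n=n_*$. Suppose that it holds for $2n$, and scale $u$ so that $|\bu_{m-2n}|=1$. Then $|\bu_{m-n}|\ge\Lambda^{0.8n}$. Take a field $\hat u$ with $|\hat\bu_{m-2n}|=1$ and $|\hat\bu_m|\ge\Lambda^{1.98n}$. It grows by a factor at least $\Lambda^{0.98n}$ on each half of $[m-2n,m]$. Since $|W(u,\hat u)|\le2$, the directions of $\bu_{m-n}$ and $\hat\bu_{m-n}$ differ by $O(\Lambda^{-1.78n})$. Hence
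\[
|\bu_m|/|\bu_{m-n}|\ge\Lambda^{0.98n}-O(\Lambda^{-0.78n})\ge\Lambda^{0.9n},
\]
which proves the claim.

For $0\le n'\le n$ the claim gives $|\bu_{m-n'}|\le\Lambda^{0.1n-n'}|\bu_m|$. This is at most $\Lambda^{-0.8n'}|\bu_m|$ if $n'\ge n/2$. The same estimates hold for $v$ with time reversed. When $k'=1$ we obtain \eqref{eq:strong}, and the first bound follows.

When $k'=k$, normalize $|\bu_m|=|\bv_m|=1$. The estimates give $[u],[v]\le\Lambda^k$. If the orbit is not $\Lambda^{4k}$-regular, then $|W(u,v)|<\Lambda^{-2k}$. So $\bu_m=\pm\bv_m+O(\Lambda^{-2k})$, and both $|\bu_{m-k}|$ and $|\bu_{m+k}|$ are $O(\Lambda^{-0.9k})$. Apply \eqref{eq:basis} to $u$ and a field $\hat u$ with $|\hat\bu_m|=|W(u,\hat u)|=1$. We get $\|A_{m-k,m+k}\|\lesssim\Lambda^{0.1k}$. By Proposition \ref{prop:growth}, this has probability at most $L^{-2+\delta}$.
\end{proof}

\subsection{Mixing with a small noise}

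Put $\rho=\Lambda^{-10k}$ and $\ell=100k$. For $\bp\in\T^2$ let $\Bc(\bp)=\bp+[-\rho,\rho]^2$, and let $\Kc h(\bp)$ be the average of a function $h$ over $\Bc(\bp)$. The operator $\Qc h=\Kc((\Kc h)\circ F^\ell)$ has the doubly stochastic kernel
\[
Q(\bp,\bq)=(2\rho)^{-4}\Leb\big(\Bc(\bp)\cap F^{-\ell}\Bc(\bq)\big).
\]

\begin{lem}\label{lem:doeblin}
There are sets $\Omega^\pm\subset\T^2$, with complements of area $O(L^{-2+\delta})$, such that $Q\ge1/200$ on $\Omega^-\times\Omega^+$. Consequently, if $J=\lceil1000\log L\rceil$ and $\int h=0$, then
\begin{equation}\label{eq:contraction}
\|\Qc^Jh\|_{L^1}\lesssim L^{-2+\delta}\|h\|_\infty.
\end{equation}
\end{lem}

\begin{proof}
Take $a=0$, $b=\ell$ and, for now, $\omega=0$. By Proposition \ref{prop:growth}, \eqref{eq:directions} and Fubini's theorem, we can choose $e^\pm$ so that the sets
\[
E^-=\{\bx_0:|\bu_\ell|\ge\Lambda^{0.98\ell}\},\qquad E^+=\{\bx_\ell:|\bv_0|\ge\Lambda^{0.98\ell}\}
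\]
have complements of area $O(L^{-2+\delta})$. Let $\Bc'(\bp)$ be the square of side $\rho$ centered at $\bp$. Let $\Omega^\pm$ be the set of $\bp$ for which $E^\pm$ fills at least $9/10$ of $\Bc'(\bp)$. By Markov's inequality, the complement of $\Omega^\pm$ has area $O(L^{-2+\delta})$.

We use Pliss's counting argument \cite{Pli}. For $\bx_0\in E^-$, the sequence $h_u(m)-0.8m$ rises from $0$ to at least $0.18\ell$ as $m$ goes from $0$ to $\ell$, and its increments are at most $0.2$. So it reaches a new maximum at least $0.9\ell$ times. Thus the first half of \eqref{eq:strong} holds for at least $4/5$ of the integers $m\in[\ell/4,3\ell/4)$. The same is true of the second half when $\bx_\ell\in E^+$.

Fix $\bp\in\Omega^-$ and $\bq\in\Omega^+$. Let $E_m^-\subset\Bc'(\bp)$ be the set of $\bx_0$ satisfying the first half of \eqref{eq:strong}, and $E_m^+\subset\Bc'(\bq)$ the set of $\bx_\ell$ satisfying the second half. The average of $\Leb E_m^-+\Leb E_m^+$ over these $m$ is at least $1.44\rho^2$. So for some $m$ both sets have area at least $0.4\rho^2$.

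By \eqref{eq:indep}, there is an $\omega$ supported on $\{m,m+1\}$, with entries in $[0,1)$, such that
\[
\P_\omega(\bx_0\in E_m^-,\ \bx_\ell\in E_m^+)\ge0.16\rho^4.
\]
The first half of \eqref{eq:strong} involves only the $x_i$ with $i\le m$, and the second only those with $i>m$. These are the coordinates of the unshifted orbits of $\bx_0$ and $\bx_\ell$ respectively. So all $\omega$-orbits in this event are $2$-regular. Apply Lemma \ref{lem:shadow} with $\omega'=0$, $B=2$ and shifts of size at most $1$. It moves $\bx_0$ and $\bx_\ell$ by $O(\lambda^{-\ell/4})=o(\rho)$, with Jacobian $1+o(1)$. Hence $\Leb(\Bc(\bp)\cap F^{-\ell}\Bc(\bq))\ge0.1\rho^4$, which proves the first assertion.

Now write $Q=\frac1{200}\mathbf 1_{\Omega^-\times\Omega^+}+Q'$ with $Q'\ge0$. The integral $\int Q'(\bp,\bq)\,d\bp$ is at most $1$, and is at most $1-\frac1{400}$ for $\bq\in\Omega^+$. If $\int h=0$, then $\int_{\Omega^+}h=O(L^{-2+\delta})\|h\|_\infty$. Therefore
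\[
\|\Qc h\|_{L^1}\le\big(1-\tfrac1{400}\big)\|h\|_{L^1}+O(L^{-2+\delta})\|h\|_\infty.
\]
Since $\Qc$ preserves the mean and does not increase the uniform norm, iteration gives \eqref{eq:contraction}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:decay}}

We may assume that $\delta<1/2$ and $\|\Phi\|=\|\Psi\|=1$. Then $\|\Phi\Psi\|\le1$, as the two factors depend on different variables.

For the first bound, apply \eqref{eq:stability} and Lemma \ref{lem:regular} with $m=0$, $\omega=0$ and $B=2$. For all $\omega'$ supported on $\{0,1\}$ with entries in $[0,1)$, we get
\[
\E_{\omega'}(\Phi\Psi)=\E(\Phi\Psi)+O(L^{-\eta/2}\log L).
\]
By \eqref{eq:indep}, the left side averages to $\E\Phi\,\E\Psi$. This proves the first bound, with $c_0=\eta/3$.

For the second, suppose $n\ge L^{2\delta}$, so that $n>J\ell$. On unshifted orbits, write $\Phi=g(\bx_0)$ and $\Psi=h(\bx_{J\ell})$, where $|g|,|h|\le1$. Choose independent random pairs $(\omega_m,\omega_{m+1})$ for $m=0,\ell,\dots,J\ell$, and set the other shifts to zero. Let the first and last pairs be uniform on $[-\rho,\rho]^2$, and let each of the others be the sum of two independent such vectors.

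The effect of the pair at $m$ is to switch from the unshifted orbit whose state at time $m$ is $(x_m,x_{m+1}-\omega_m)$ to the one whose state is $(x_m-\omega_{m+1},x_{m+1})$. This is a translation by $(-\omega_{m+1},\omega_m)$. So the average over $\omega$ of $\E_\omega(\Phi\Psi)$ equals $\int g\,\Qc^Jh$. By \eqref{eq:contraction}, this is $\E\Phi\,\E\Psi+O(L^{-2+\delta})$.

For each realization of $\omega$, remove the $J+1$ pairs one at a time. At each step use \eqref{eq:stability} and Lemma \ref{lem:regular} with $B=\Lambda^{4k}$, noting that $2\rho B^2\le2\Lambda^{-2k}$. We obtain
\[
|\E_\omega(\Phi\Psi)-\E(\Phi\Psi)|\lesssim L^{-2+\delta}\log^2L.
\]
This proves the second bound with $2\delta$ in place of $\delta$. Since $\delta$ can be taken arbitrarily small, the theorem follows. \qed

\section{Central Limit Theorem}

\subsection{Proof of Theorem \ref{thm:CLT}}

We use Lindeberg's replacement method, with a smoothed maximum as in \cite{Cha}. By approximation in total variation, we may assume that the initial law has a $C^1$ density $g$. Since $(x_{-1},x_0)=(x-y,x)$, this density is an observable on $[-1,0]$ of bounded norm. Put $\xi_n=\phi(x_n)$, and let $\Gamma_n$ be independent centered Gaussians of variance $\int\phi^2$.

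\begin{lem}\label{lem:lindeberg}
Let $N$ be as in Theorem \ref{thm:CLT}. Let $\Xi=\Xi_L$ be a bounded $C^3$ function on $\R^N$ whose partial derivatives of order $p=1,2,3$ are $O(\tau^p)$, where $\tau=N^{-1/2}\log^2N$. Then
\[
\E\big(g\,\Xi(\xi_1,\dots,\xi_N)\big)-\E\,\Xi(\Gamma_1,\dots,\Gamma_N)\to0\qquad\text{as }L\to\infty.
\]
\end{lem}

\begin{proof}
Fix $0<\delta<\min(c_0,2-\gamma/2)$. Put
\[
\Xi_n(y_1,\dots,y_n)=\E\,\Xi(y_1,\dots,y_n,\Gamma_{n+1},\dots,\Gamma_N).
\]
The difference to be estimated is the sum over $1\le n\le N$ of
\[
\E\big(g\,\Xi_n(\xi_1,\dots,\xi_n)\big)-\E\big(g\,\Xi_{n-1}(\xi_1,\dots,\xi_{n-1})\big).
\]
By Taylor's formula in the $n$-th variable, this term equals
\[
\E(\Phi_1\xi_n)+\tfrac12\E\big(\Phi_2(\xi_n^2-\textstyle\int\phi^2)\big)+O(\tau^3),\qquad
\Phi_p=g\,\partial_n^p\Xi_n(\xi_1,\dots,\xi_{n-1},0).
\]
Here $\Phi_p$ is an observable on $[-1,n-1]$ with $\|\Phi_p\|\lesssim\tau^p$. By stationarity and Theorem \ref{thm:decay}, the second expectation is $O(\tau^2L^{-c_0})$ and the first is $O(\tau L^{-c_0})$.

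For $n>L^\delta$ we improve the latter bound. Let $\Phi_1'$ be obtained from $\Phi_1$ by replacing $\xi_j$ with $0$ for all $j>n-L^\delta$. Then $\|\Phi_1'\|\lesssim\tau$ and $\|\Phi_1-\Phi_1'\|\lesssim L^\delta\tau^2$. The two bounds of Theorem \ref{thm:decay} give
\[
\E(\Phi_1\xi_n)=\E(\Phi_1'\xi_n)+\E((\Phi_1-\Phi_1')\xi_n)=O(\tau L^{-2+\delta}+\tau^2L^{\delta-c_0}).
\]
The total error is therefore
\[
O\big(N\tau L^{-2+\delta}+N\tau^2L^{\delta-c_0}+N\tau^3+\tau L^{\delta-c_0}\big).
\]
Each term tends to zero, because $N\to\infty$ and $N\le L^\gamma$.
\end{proof}

Apply the lemma to smooth compactly supported functions of finitely many normalized partial sums. This gives convergence of the finite-dimensional distributions.

For tightness, fix $s>0$. Let $\Theta(y_1,\dots,y_N)$ be the maximum of the $O(N^2)$ linear forms
\[
\ell_\nu(y)=\pm N^{-1/2}(y_{i+1}+\dots+y_j),\qquad0\le j-i\le sN.
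\]
With $b=\log^2N$, the function $\tilde\Theta=b^{-1}\log\sum_\nu e^{b\ell_\nu}$ differs from $\Theta$ by $O(1/\log N)$. Its partial derivatives of order $p\le3$ are $O(b^{p-1}N^{-p/2})$. So the lemma applies to a smooth cutoff function of $\tilde\Theta$. For every $a>0$ it gives, under the initial density $g$,
\[
\limsup_{L\to\infty}\P\big(\Theta(\xi_1,\dots,\xi_N)\ge2a\big)\le\limsup_{L\to\infty}\P\big(\Theta(\Gamma_1,\dots,\Gamma_N)\ge a\big).
\]
The right side tends to zero as $s\to0$, by the continuity of Brownian paths. This proves tightness in $C[0,1]$, and with it Theorem \ref{thm:CLT}. \qed

\subsection{Proof of Theorem \ref{thm:sharp}}

Write $L=L_j$ and $N=N_j$. Fix $0<\delta<1/10$ with $2+(3+5r)\delta<\gamma/2$.

\emph{Step 1: a trapped set.} Choose $x_*$ with $L\sin(2\pi x_*)=j$ and $L\cos(2\pi x_*)=-3/(4\pi)$. Then $\bx_*=(x_*,x_*)$ is a fixed point of $F$, and $f'(x_*)=1/2$. In the coordinate $\bp=L(\bx-\bx_*)$, the maps $F$ have derivatives of each positive order bounded uniformly in $j$. They share the same linear part, which has trace $1/2$. Its eigenvalues lie on the unit circle. They are not roots of unity, since $1/2$ is not an algebraic integer.

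For every $p\ge3$, the Birkhoff normal form \cite[\S23]{SM} therefore provides a polynomial $I_j$ such that
\[
I_j\circ F-I_j=O(|\bp|^p)\qquad\text{near }0.
\]
Here $I_j$ is a fixed positive definite quadratic form plus terms of higher order. Its coefficients are polynomials in finitely many Taylor coefficients of the map, so all bounds are uniform in $j$. An orbit starting in $\{|\bp|\le L^{-\delta}\}$ thus remains in $\{|\bp|\lesssim L^{-\delta}\}$ for a time $\gtrsim L^{(p-2)\delta}$. Taking $p$ large, we find a set of orbits of probability $\gtrsim L^{-2-2\delta}$ on which $|x_i-x_*|\le1/L$ for all $0\le i\le N$.

\emph{Step 2: a localized observable.} The maps $\phi\mapsto N_j^{-1/2}S_{N_j}\phi$ are continuous and linear from the mean-zero $C^r$ functions to the space of random variables with convergence in probability. In the latter space, bounded sets are exactly the tight families. Suppose that the theorem fails. Then these maps are pointwise bounded on a set of second category. By the Banach--Steinhaus theorem \cite[Theorem 2.5]{Rud}, they are equicontinuous. Hence $N_j^{-1/2}S_{N_j}\phi_j\to0$ in probability whenever $\phi_j\to0$ in that space of functions.

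Take a bump function with values in $[0,1]$ and $C^r$ norm $O(L^{5r\delta})$, supported in an interval of length $L^{-5\delta}$ and equal to $1$ within distance $1/L$ of $x_*$. Let $\psi$ be this function minus its mean, so that $\psi\ge-L^{-5\delta}$. Put $R=NL^{-2-3\delta}$. By the choice of $\delta$, $\sqrt N\psi/R\to0$ in $C^r$. Therefore
\begin{equation}\label{eq:small}
S_N\psi/R\to0\qquad\text{in probability.}
\end{equation}

\emph{Step 3: the drift.} Put $q=\lceil L^{2-2\delta}\rceil$. In $[1,N]$ choose $q$ blocks of $\lfloor N/q\rfloor-\lceil L^\delta\rceil$ consecutive times, separated by gaps of $\lceil L^\delta\rceil$ times. Let $Y_\nu$ be the sum of $\psi(x_i)/R$ over the $\nu$-th block. The $Y_\nu$ are identically distributed, with $\E Y_1=0$ and $Y_1\ge-1$. By Step 1, $Y_1\gtrsim L^{5\delta}$ with probability $\gtrsim L^{-2-2\delta}$.

Only $O(qL^\delta)=o(R)$ times lie outside the blocks. So \eqref{eq:small} gives $\sum_\nu Y_\nu\to0$ in probability. Let $\chi(t)=\E e^{\mathrm itY_1}$. Applying Theorem \ref{thm:decay} across each gap, we get
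\[
\chi(t)^q=\E\exp\Big(\mathrm it\sum_\nu Y_\nu\Big)+O(qL^{-2+\delta})\to1,
\]
uniformly for $t\in[0,1]$. Taking the continuous logarithm that vanishes at $t=0$, we deduce that $q(\chi(1)-1)\to0$.

For $y\ge-1$ one has $\frac y2\mathbf 1_{\{y\ge2\}}\le y-\sin y+1-\cos y$. Since $\E Y_1=0$, it follows that
\[
L^\delta\lesssim q\,\E\big(Y_1\mathbf 1_{\{Y_1\ge2\}}\big)\le2q\big(1-\operatorname{Re}\chi(1)-\operatorname{Im}\chi(1)\big)\to0.
\]
This contradiction proves Theorem \ref{thm:sharp}. \qed

\section{Diffusive limit for the slow-fast system}

We now prove Theorem \ref{thm:diffusion}. Put $L=\e^{-\alpha}$, $s=\e^{1+\alpha}$ and $N=\lceil T\e^{-2}\rceil$. Since $\alpha>1/2$, we can fix $\gamma\in(2/\alpha,4)$, and then $N\le L^\gamma$ for small $\e$.

The first coordinate of $G_\e^n(X,Z)$ is the first coordinate of $F_L^n(X,Z/s\bmod1)$. With $\phi(x)=\sin(2\pi x)$, we therefore have
\[
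Z_n^\e-Z=\e\sum_{i=0}^{n-1}\phi(x_i)=\e S_n\phi+O(\e),
\]
uniformly in $n$.

If $(X,Z)$ has density $\varrho$, then $(X,Z/s\bmod1)$ has density $\sum_{i\in\Z}s\,\varrho(x,s(y+i))$ on $\T^2$. As $s\to0$, this converges in $L^1$ to $g(x,y)=\int\varrho(x,z)\,dz$. Indeed, for continuous compactly supported $\varrho$ it is a Riemann sum, and the general case follows by approximation in $L^1$. So, with an error that tends to zero in total variation, we may use the fixed initial density $g$.

Theorem \ref{thm:CLT} now applies. Since $\e\sqrt N\to\sqrt T$ and $\int\phi^2=1/2$, Brownian scaling shows that $t\mapsto Z^\e_{t\e^{-2}}-Z$ converges in distribution in $C[0,T]$ to Brownian motion with variance $t/2$. \qed

\end{document}
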